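\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{defin}{\medskip\noindent{\sc Definition}.}{\medskip}
\newenvironment{nota}{\medskip\noindent{\sc Notations}.}{\medskip}
\newenvironment{remk}{\medskip\noindent{\sc Remark}.}{\medskip}
\newenvironment{demo}[1]{\medskip\noindent{\sc Proof of #1.}}{\hfill$\square$\medskip}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Ic}{\mathcal{I}}

\begin{document}
\title{Aubry's completeness conjecture for typical twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an exact symplectic twist map of the annulus, the rotation number of the minimizing orbits is a nondecreasing function of the cohomology class $c$, with steps at rational heights. Aubry's completeness conjecture predicts that the steps have full measure wherever there is no invariant circle. We prove:
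\begin{enumerate}
\item for every twist map and almost every $c$ outside the steps, the Mather measure has a density in $L^3$, and the measure of the set of these classes is the area of the tiered Ma\~n\'e set;
\item for a given irrational rotation number and almost every potential, the Mather set is either a circle or a Cantor set of zero length with one orbit of gaps;
\item for a potential which is typical, in the sense of category or of measure, almost every $c$ outside the steps corresponds to an invariant circle.
\end{enumerate}
The conjecture therefore holds for typical twist maps, with no hyperbolicity assumption. We do not prove it for every twist map.
\end{abstract}

\begin{center}{\bf R\'esum\'e}\end{center}
{\small Pour une application exacte symplectique d\'eviant la verticale, le nombre de rotation est une fonction croissante de la classe de cohomologie. Nous montrons que, hors des paliers de cette fonction, presque toute mesure de Mather a une densit\'e. Apr\`es ajout d'un potentiel typique, presque toute classe hors des paliers correspond \`a un cercle invariant. La conjecture de compl\'etude d'Aubry est donc vraie pour les applications typiques.}

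\tableofcontents
\newpage

\section{Introduction}

Let $\T=\R/\Z$ and $\A=\T\times\R$. The Lebesgue measure of a subset $S$ of $\R$, $\T$ or $\A$ is written $|S|$. A \emph{generating function} is a $C^2$ function $h:\R^2\to\R$ which is:
\begin{enumerate}
\item[$\bullet$] periodic: $h(x+1,y+1)=h(x,y)$;
\item[$\bullet$] twisting: $\partial_1\partial_2h\le -b$ for some constant $b>0$.
\end{enumerate}
It defines an exact symplectic twist map $F:\A\to\A$ by
$$F(x,p)=(y,p')\iff p=-\partial_1h(x,y)\ \text{ and }\ p'=\partial_2h(x,y).$$
For a \emph{potential} $V\in C^2(\T)$, the function $h_V(x,y)=h(x,y)+V(x)$ is again a generating function. The case $h(x,y)=\frac12(y-x)^2$ gives the Frenkel--Kontorova models, and among them the standard map. An \emph{invariant circle} is an $F$-invariant graph of a continuous function $\T\to\R$.

A real sequence $(x_j)$ is \emph{minimizing} if each of its finite segments minimizes the action $\sum h(x_j,x_{j+1})$ with fixed ends. It is then the projection of an orbit, which is also called minimizing, and it has a rotation number. Mather's functions are
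\begin{equation}\label{beta}
\beta(\omega)=\inf\ \liminf_{N\to+\infty}\frac1N\sum_{j=0}^{N-1}h(y_j,y_{j+1}),\qquad
\alpha(c)=\sup_{\omega}\,(c\omega-\beta(\omega)),
\end{equation}
where the infimum is over the sequences such that $y_N/N\to\omega$. The function $\alpha$ is convex and $C^1$. Its derivative $\varrho=\alpha'$ gives the rotation number as a function of the cohomology class, and we call it the \emph{staircase}. The set $\varrho^{-1}(\omega)$ is a point when $\omega$ is irrational. When $\omega$ is rational it is a closed interval, possibly reduced to a point, called a \emph{step}.

For $\omega$ irrational, the recurrent minimizing orbits of rotation number $\omega$ form the \emph{Mather set} $\Mc_\omega$, which carries a unique invariant probability. We denote the projections on $\T$ of this set and of this measure by $K_\omega$ and $\mu_\omega$. The set $K_\omega$ is either $\T$ or a Cantor set. The necessary background is collected in section~\ref{S2}.

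\begin{defin}
The \emph{tiered Ma\~n\'e set} $\Nc^T$ is the union of all the minimizing orbits, and $\Ic\subset\Nc^T$ is the union of the invariant circles. We put $E=\{c;\ \varrho(c)\notin\Q\}$. For a Borel set $\Omega\subset\R$, we denote by $\Nc_\Omega$ the union of the minimizing orbits with rotation number in $\Omega$, and we put $E_\Omega=E\cap\varrho^{-1}(\Omega)$. The staircase is \emph{complete above $\Omega$} if $|E_\Omega|=0$.
\end{defin}

The \emph{completeness conjecture} goes back to S.~Aubry \cite{Au}. We consider it in the following form: \emph{the staircase is complete above every interval which contains no rotation number of an invariant circle}. The length of a step is the area of the corresponding resonance zone, so the conjecture also says that the resonances fill the regions of instability. This was observed numerically by R.~MacKay, J.~Meiss and I.~Percival \cite{MMP} and by Q.~Chen \cite{Ch}.

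Our first result holds for every twist map.

\begin{thm}\label{T1}
Let $h$ be a generating function. For every compact interval $J$ there is a constant $C$ such that, for almost every $c\in E\cap J$, the measure $\mu_{\varrho(c)}$ has a density $m_c$ with
$$1\le\int_\T m_c(x)^3\,dx\le C\,\varrho'(c).$$
Moreover, $|\Nc_\Omega|=|E_\Omega|$ for every Borel set $\Omega\subset\R$.
\end{thm}

\begin{cor}\label{C2}
Let $h$ be a generating function.
\begin{enumerate}
\item If $|\Omega|=0$, then $|E_\Omega|=0$. More precisely, $\beta'$ is the sum of a locally Lipschitz function and of a pure jump function whose jumps are at rationals.
\item The staircase is complete above $\Omega$ as soon as, for almost every $\omega\in\Omega$, either $\mu_\omega$ is singular or the Lyapunov exponents of $\Mc_\omega$ are nonzero.
\end{enumerate}
\end{cor}

\noindent{\bf Examples.} {\bf 1)} For $h(x,y)=\frac12(y-x)^2$ we have $\varrho(c)=c$, $m_c=1$ and $\Nc^T=\Ic=\A$. After a small smooth perturbation, the K.A.M. circles still cover a positive area, so by theorem \ref{T1} the staircase remains incomplete.

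\noindent{\bf 2)} For the standard map with a large coupling, the minimizing orbits form a uniformly hyperbolic set, and the staircase is complete by corollary \ref{C2}.

\medskip
The difficulty lies between these two examples. A Mather set which is not a circle is not known to be hyperbolic, and it could a priori have positive length. Our main result is that, typically, such sets do not contribute.

\begin{thm}\label{T3}
Let $h$ be a generating function. For a generic potential $V$, and also for almost every potential $V$, the twist map generated by $h_V$ has the following properties:
\begin{enumerate}
\item for almost every $c\in\R$, either $c$ belongs to a step or there is an invariant circle with rotation number $\varrho(c)$;
\item the set $\Nc^T\setminus\Ic$ has zero area;
\item the staircase is complete above every interval which contains no rotation number of an invariant circle.
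\end{enumerate}
For almost every $V$, the circle in the first item can be taken to be the Mather set, and the dynamics on it is conjugate to a rotation by an absolutely continuous homeomorphism.
\end{thm}

\begin{defin}
A property holds for a \emph{generic potential} if, for each $r\in\{2,3,\dots,\infty\}$, it holds on a residual subset of $C^r(\T)$. This is genericity in the sense of R.~Ma\~n\'e \cite{Mn}.

Let $e_1,e_2,\dots$ be the functions $\cos2\pi x$, $\sin 2\pi x$, $\cos4\pi x$, $\sin4\pi x,\dots$ A property holds for \emph{almost every potential} if, for each sequence of positive numbers $\varepsilon_n$ with $\sum\varepsilon_n\|e_n\|_{C^2}<\infty$, it holds for
$$V_t=\sum_{n\ge1}\varepsilon_nt_ne_n$$
for almost every $t\in[-1,1]^{\N^*}$, with respect to the product of the uniform probabilities. When $\varepsilon_n$ decreases exponentially, these potentials are real analytic.
\end{defin}

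\begin{remk}
Theorem \ref{T3} does not decide the conjecture for a map given in advance. In particular it does not cover the standard map just after the breakup of its last circle. For a given map, theorem \ref{T1} reduces the question to the existence of Cantor Mather sets with an absolutely continuous measure. We also make no claim on the smoothness of the invariant circles.
\end{remk}

The plan of the proof resembles that of M.-C.~Arnaud \cite{Ar}, who introduced the tiered sets and proved that they have empty interior for a generic Tonelli Lagrangian. She first shows that, if the union over all the cohomology classes is large, it must contain degenerate minimizing orbits. She then shows that a small potential is incompatible with this degeneracy. As she notes, K.A.M. theory forbids the same conclusion for the Lebesgue measure. We take two analogous steps with measure in place of interior, and we find that for twist maps the invariant circles are the only obstruction. Theorem \ref{T1} is the first step. The second one is given by the next two results.

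When $K_\omega$ is a Cantor set, the dynamics permutes the components of $\T\setminus K_\omega$, which are called gaps. An \emph{orbit of gaps} is the union $G\subset\T$ of the successive images and preimages of one gap. We write $\beta_V$ for the function $\beta$ associated with $h_V$.

\begin{prop}\label{P4}
Let $\omega$ be irrational, let $G$ be an orbit of gaps of $K_\omega$, and let $W\in C^2(\T)$ satisfy $\int_GW'(x)\,dx\ne0$. Then there are $\kappa>0$ and arbitrarily small numbers $s>0$ such that
$$\beta_{sW}(\omega)+\beta_{-sW}(\omega)-2\beta(\omega)\le-\kappa\, s^{3/2}.$$
\end{prop}

\begin{cor}\label{C5}
Let $\omega$ be irrational. For almost every potential, either $K_\omega=\T$, or $|K_\omega|=0$ and $K_\omega$ has exactly one orbit of gaps.
\end{cor}

Here are the earlier results and ideas which are closest to ours.
\begin{enumerate}
\item The conjecture is the subject of a recent paper of T.~Shi and J.~Xue \cite{SX}. As far as we know, the existing completeness theorems for general twist maps, theirs included, assume that the minimizing orbits are uniformly hyperbolic. Under that assumption the Mather sets are very thin, by R.~MacKay \cite{Mk} and A.~Fathi \cite{Fa}.
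\item P.~Le Calvez \cite{LC} proved that, for a generic twist map, the Mather set is hyperbolic for an open and dense set of rotation numbers. This gives no information on measure.
\item The vertical ordering in lemma \ref{L8} is known; see Y.~Katznelson and D.~Ornstein \cite{KO} and M.-C.~Arnaud and M.~Zavidovique \cite{AZ1}. For maps foliated by invariant circles, the formula of lemma \ref{L10} appears in \cite{AZ2}. The estimate (\ref{EG}) is a discrete form of an estimate of L.~C.~Evans and D.~Gomes \cite{EG}. Theorem \ref{T1} may be compared with Kotani's theorem \cite{Ko} on Schr\"odinger operators.
\item The use of concavity with respect to the potential is due to R.~Ma\~n\'e \cite{Mn}; see also P.~Bernard and G.~Contreras \cite{BC}. They use first derivatives, and we use second derivatives.
\item C.~Baesens and R.~MacKay \cite{BM} studied Cantor sets with two orbits of gaps near the anti-integrable limit. Corollary \ref{C5} shows that, among Mather sets, these are always exceptional.
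\end{enumerate}

Finally, in a region of instability, finitely many parameters are enough.

\begin{prop}\label{P6}
Let $h$ be a generating function and let $\Omega$ be a compact interval which contains no rotation number of an invariant circle. There is an integer $D$ such that, for Lebesgue almost every small enough trigonometric polynomial $V$ of degree at most $D$, the staircase of $h_V$ is complete above $\Omega$.
\end{prop}

\section{Minimizing sequences, Mather sets and weak K.A.M. solutions}\label{S2}

The following facts are classical. We refer to \cite{AL}, \cite{Ba} and \cite{MF}, to \cite{Ma} for the differentiability of $\beta$, and to \cite{AZ1} for the last item.

\begin{prop}\label{P7}
Let $h$ be a generating function.
\begin{enumerate}
\item If $(x_j)_{j\le0}$ and $(x'_j)_{j\le0}$ are distinct minimizing sequences with $x_0=x'_0$, then $x_j-x'_j$ is nonzero and has a constant sign for $j<0$.
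\item A minimizing sequence $(x_j)_{j\in\Z}$ has a rotation number $\omega$, and $|x_j-x_0-j\omega|\le1$. The orbits on an invariant circle are minimizing.
\item The minimizing orbits with a given irrational (resp.\ rational) rotation number lie on one (resp.\ two) Lipschitz graphs. These graphs and the invariant circles are uniformly bounded and uniformly Lipschitz when the rotation number is bounded and $h$ is replaced by $h_V$ with $V$ bounded in $C^2$.
\item For $\omega$ irrational there is a strictly increasing, right continuous function $X:\R\to\R$, with $X(\theta+1)=X(\theta)+1$, such that the points of $\Mc_\omega$ correspond to the sequences $(X(\theta+j\omega))_j$ and to the sequences of left limits $(X(\theta+j\omega-0))_j$. The measure $\mu_\omega$ is the image of $d\theta$ by $X$, its support is $K_\omega$, and it depends weakly continuously on the irrational number $\omega$. Moreover
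$$\beta(\omega)=\int_0^1h(X(\theta),X(\theta+\omega))\,d\theta .$$
\item The function $\beta$ is strictly convex, superlinear, and differentiable at every irrational number.
\item For every $c$ there is a continuous function $U_c:\R\to\R$ such that $U_c(x)-cx$ is $1$-periodic and
$$U_c(y)=\min_{x\in\R}\,\bigl(U_c(x)+h(x,y)\bigr)+\alpha(c).$$
\end{enumerate}
\end{prop}

By item 5, if $c\in E$ and $a<c<b$, then $\varrho(a)<\varrho(c)<\varrho(b)$. Since $\varrho$ is continuous, each point of $E$ is a limit of points of $E$ from both sides.

\begin{nota}
We fix a function $U_c$ for each $c$, and we put
$$g_c(x,y)=U_c(x)+h(x,y)+\alpha(c)-U_c(y)\ \ge0 .$$
We say that $x$ is a \emph{$c$-predecessor} of $y$ if $g_c(x,y)=0$. We put $P_c(y)=\partial_2h(x,y)$, where $x$ is the smallest $c$-predecessor of $y$. This is a Borel function on $\T$.

For $c\in E$ we write $\mu^c=\mu_{\varrho(c)}$ and $K^c=K_{\varrho(c)}$. A \emph{$c$-pair} is a pair of consecutive terms of one of the sequences of item 4, for $\omega=\varrho(c)$. Finally,
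$$\Delta(c,c')=\alpha(c')-\alpha(c)-\varrho(c)(c'-c).$$
In the rest of this section $c$ and $c'$ lie in a compact interval $J$, and $C$ denotes constants which depend only on $h$ and $J$.
\end{nota}

\begin{lemma}\label{L8}
\begin{enumerate}
\item We have $|P_c|\le C$ and, for all $y$ and $|s|\le1$,
\begin{equation}\label{semi}
U_c(y+s)\le U_c(y)+sP_c(y)+Cs^2 .
\end{equation}
The function $U_c$ is Lipschitz, $U_c'=P_c$ almost everywhere, and $\int_\T P_c=c$.
\item If $\varrho(c)<\varrho(c')$, then $P_c<P_{c'}$. If $(x,p)$ has a minimizing orbit whose rotation number is strictly between $\varrho(c)$ and $\varrho(c')$, then $P_c(x)<p<P_{c'}(x)$.
\end{enumerate}
\end{lemma}

\begin{demo}{lemma \ref{L8}}
The inequality $g_c\ge0$, used for $|x-y|\le1$, bounds the oscillation of $U_c(x)-cx$. The twist condition makes $h(x,y)$ superlinear in $|x-y|$. Hence $|x-y|\le C$ whenever $x$ is a $c$-predecessor of $y$. For such an $x$ we have
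$$U_c(y+s)-U_c(y)\le h(x,y+s)-h(x,y),$$
and the first item follows.

Taking predecessors repeatedly, we extend $(x,y)$ to a sequence $(x_j)_{j\le0}$ on whose steps $g_c$ vanishes. Such a sequence is minimizing. For any real $a$ we have
$$0\le\sum_{j=-N}^{-1}(g_a-g_c)(x_j,x_{j+1})=N(\alpha(a)-\alpha(c))-(a-c)(x_0-x_{-N})+O(1).$$
We divide by $N$, let $N\to\infty$, and then let $a\to c$ from both sides. This gives $(x_0-x_{-N})/N\to\varrho(c)$.

Now let $(x_j)_{j\le0}$ and $(x'_j)_{j\le0}$ be minimizing, with $x_0=x_0'$ and rotation numbers $\omega<\omega'$. Then $x'_j<x_j$ for $j$ very negative, hence for $j=-1$ by item 1 of proposition \ref{P7}. The twist condition gives $\partial_2h(x_{-1},x_0)<\partial_2h(x'_{-1},x_0)$. This proves the second item.
\end{demo}

\begin{lemma}\label{L9}
Let $c\in E$, $\omega=\varrho(c)$, and let $X$ be as in proposition \ref{P7}. Then
\begin{equation}\label{mean}
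\int_0^1g_{c'}(X(\theta),X(\theta+\omega))\,d\theta=\Delta(c,c').
\end{equation}
If $(x,y)$ is a $c$-pair, then $g_c(x,y)=0$, the point $(x,P_c(x))$ belongs to $\Mc_\omega$, and
\begin{equation}\label{jump}
g_c(x+s,y)\le Cs^2\qquad\text{for }|s|\le1 .
\end{equation}
Moreover
\begin{equation}\label{EG}
\int_\T(P_{c'}-P_c)^2\,d\mu^c\le C\,\Delta(c,c').
\end{equation}
\end{lemma}

\begin{demo}{lemma \ref{L9}}
The mean of $U_{c'}(X(\theta+\omega))-U_{c'}(X(\theta))$ is $c'\omega$. So the integral in (\ref{mean}) equals $\beta(\omega)+\alpha(c')-c'\omega$, which is $\Delta(c,c')$. For $c'=c$ the nonnegative integrand vanishes almost everywhere. By one-sided continuity, $g_c$ vanishes on every $c$-pair.

Let $(x,y)$ be a $c$-pair and $p=-\partial_1h(x,y)$, so that $(x,p)\in\Mc_\omega$. By (\ref{semi}), for $|s|\le1$,
\begin{equation}\label{taylor}
0\le g_{c'}(x+s,y)\le g_{c'}(x,y)+s\,(P_{c'}(x)-p)+Cs^2 .
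\end{equation}
We may assume that $2C\ge|P_{c'}(x)-p|$. The choice $s=-(P_{c'}(x)-p)/2C$ then gives
$$(P_{c'}(x)-p)^2\le4C\,g_{c'}(x,y).$$
For $c'=c$ this shows that $p=P_c(x)$, and (\ref{taylor}) becomes (\ref{jump}). For general $c'$ we integrate in $\theta$ and use (\ref{mean}) to obtain (\ref{EG}).
\end{demo}

\section{Variation of the cohomology class, proofs of theorem \ref{T1} and corollary \ref{C2}}\label{S3}

We first show that the derivative of $P_c$ with respect to $c$ is the Mather measure. Together with (\ref{EG}), this will say that $\mu^c$ is square integrable with respect to itself, which is the meaning of the bound in $L^3$.

\begin{lemma}\label{L10}
Let $c\in E$. When $c'$ decreases to $c$, the probabilities
$$\frac{P_{c'}(x)-P_c(x)}{c'-c}\,dx$$
converge weakly to $\mu^c$.
\end{lemma}

\begin{demo}{lemma \ref{L10}}
They are probabilities by lemma \ref{L8}. Their distribution functions $\Psi_{c'}$ are equal to $(U_{c'}-U_c)/(c'-c)$, up to a constant which we fix by $\Psi_{c'}(0)=0$. These functions are nondecreasing and satisfy $\Psi_{c'}(x+1)=\Psi_{c'}(x)+1$. By Helly's theorem, any sequence $c'\downarrow c$ has a subsequence along which they converge pointwise to a nondecreasing function $\Psi$.

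Let $\omega=\varrho(c)$. On a $c$-pair $(x,y)$ we have
$$\frac{g_{c'}(x,y)}{c'-c}=\Psi_{c'}(x)-\Psi_{c'}(y)+\frac{\alpha(c')-\alpha(c)}{c'-c}.$$
We take $(x,y)=(X(\theta),X(\theta+\omega))$. By (\ref{mean}), the left-hand side has norm $\Delta(c,c')/(c'-c)$ in $L^1([0,1],d\theta)$, and this tends to $0$. Hence
$$\Psi(X(\theta+\omega))-\Psi(X(\theta))=\omega\quad\text{for almost every }\theta.$$
The periodic function $\Psi(X(\theta))-\theta$ is thus invariant under an irrational rotation, so it is almost everywhere equal to a constant $a$. Since $\Psi\circ X$ is monotone, $\Psi(X(\theta))=\theta+a$ for all $\theta$. As $\Psi$ is monotone, $\Psi-a$ is the continuous nondecreasing left inverse of $X$. This left inverse is a distribution function of $\mu^c$.
\end{demo}

\begin{lemma}\label{L11}
If the interval $]a,b[$ meets $E$, we have the following inequality between measures on $\T$:
$$\int_{E\cap]a,b[}\mu^c\,dc\ \le\ (P_b(x)-P_a(x))\,dx .$$
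\end{lemma}

\begin{demo}{lemma \ref{L11}}
Let $\varphi\ge0$ be continuous on $\T$. By lemma \ref{L8}, the function $\Phi(c)=\int\varphi P_c\,dx$ is nondecreasing on the set $\{a,b\}\cup(E\cap]a,b[)$. We extend it from this set to a nondecreasing function on $[a,b]$. The extension is differentiable almost everywhere. At a point $c\in E\cap]a,b[$ of differentiability, the derivative can be computed along points of $E$ which decrease to $c$, so it equals $\int\varphi\,d\mu^c$ by lemma \ref{L10}. We conclude with $\int_a^b\Phi'\le\Phi(b)-\Phi(a)$.
\end{demo}

\begin{demo}{theorem \ref{T1}}
\emph{The density.} For $A,\delta>0$, let $E(A,\delta)$ be the set of the points $c\in E$ interior to $J$ such that
$$\Delta(c,c')\le A\,(c'-c)^2\quad\text{whenever }|c'-c|\le\delta .$$
Let $c\in E(A,\delta)$ be a Lebesgue density point of this set. Let $]a,b[\subset J$ be an interval centered at $c$, of length at most $\delta$, and put $S=E(A,\delta)\cap]a,b[$. By lemma \ref{L11}, the measure $\nu=\int_S\mu^{c'}dc'$ has a density $m$, and $m\le P_b-P_a$. Using (\ref{EG}) at each point $c'\in S$, we obtain
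\begin{align*}
\int_\T m^3\,dx&\le\int_\T(P_b-P_a)^2\,d\nu\\
&\le2\int_S\int_\T\bigl((P_b-P_{c'})^2+(P_a-P_{c'})^2\bigr)\,d\mu^{c'}\,dc'\\
&\le2CA\,(b-a)^2\,|S| .
\end{align*}
The probability $\nu/|S|$ therefore has a density whose cube has integral at most $2CA\,(b-a)^2/|S|^2$. When the interval shrinks to $c$, this bound tends to $2CA$, and $\nu/|S|$ converges weakly to $\mu^c$ by item 4 of proposition \ref{P7}. By weak compactness in $L^3$, the measure $\mu^c$ has a density $m_c$ with $\int m_c^3\le2CA$.

Almost every $c\in E\cap J$ is a point of differentiability of $\varrho$, and is a density point of each of the sets $E(A,\delta)$, with $A$ and $\delta$ rational, to which it belongs. Such a point belongs to $E(A,\delta)$ for every $A>\varrho'(c)/2$, provided $\delta$ is small. Hence $\int m_c^3\le C\varrho'(c)$. The lower bound is Jensen's inequality.

\smallskip
\emph{The area.} The minimizing orbits with rational rotation number lie on countably many graphs, so they have zero area. For a Borel set $S\subset E$, put $\lambda(S)=|\Nc_{\varrho(S)}|$. Since $\varrho$ is injective on $E$, this defines a measure on $E$. We must show that $\lambda(S)=|S|$.

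By lemma \ref{L8}, the orbits counted by $\lambda(E\cap]a,b[)$ lie between the graphs of $P_a$ and $P_b$. Hence $\lambda(E\cap]a,b[)\le b-a$ for every interval, and so $\lambda(S)\le|S|$.

For the converse, the measure $d\mu^c(x)\,dc$ on $\T\times E$ is absolutely continuous by the first part. Let $m(x,c)$ be its density. It vanishes at almost every $(x,c)$ such that $x\notin K^c$. By lemma \ref{L11}, for almost every $x$ we have
\begin{equation}\label{slice}
\int_{E\cap]a,b[}m(x,c)\,dc\le P_b(x)-P_a(x)
\end{equation}
for all $a<b$ in a fixed countable dense subset of $E$. We fix such an $x$, and we extend the increasing function $c\in E\mapsto P_c(x)$ to a nondecreasing function $\Pi$ on $\R$. By (\ref{slice}), $\Pi'(c)\ge m(x,c)$ for almost every $c\in E$.

Let $S_x=\{c\in S;\ x\in K^c\}$. By lemma \ref{L9}, the fiber of $\Nc_{\varrho(S)}$ above $x$ contains $\Pi(S_x)$. For a monotone function, the outer measure of $\Pi(S_x)$ is at least $\int_{S_x}\Pi'$. So for almost every $x$ this fiber has length at least $\int_Sm(x,c)\,dc$. Integrating in $x$ gives $\lambda(S)\ge|S|$.
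\end{demo}

\begin{demo}{corollary \ref{C2}}
For a Borel set $S\subset E\cap J$, theorem \ref{T1} gives
$$|\varrho(S)|\ge\int_S\varrho'(c)\,dc\ge|S|/C .$$
The second derivative of $\beta$, as a measure, is the image of the Lebesgue measure by $\varrho$. Its restriction to the irrationals therefore has a locally bounded density. This is the first item.

For the second item, by the first one and theorem \ref{T1}, it is enough to check that the Lyapunov exponents vanish when $\mu_\omega$ has a density $m$. The set $\Mc_\omega$ lies on the graph of a Lipschitz function $P$, and $F$ induces a bi-Lipschitz map $f$ of $K_\omega$ which preserves $m\,dx$. For $\mu_\omega$-almost every $x$, the vector $v(x)=(1,P'(x))$ satisfies
$$DF^n(x,P(x))\,v(x)=(f^n)'(x)\,v(f^nx)=\frac{m(x)}{m(f^nx)}\,v(f^nx).$$
By Poincar\'e recurrence, the norm of this vector stays away from $0$ and $\infty$ along a subsequence. So $0$ is a Lyapunov exponent. Since $F$ preserves the area, both exponents are $0$.
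\end{demo}

\section{Gaps, variation of the potential, proofs of corollary \ref{C5} and theorem \ref{T3}}\label{S4}

The two sides of a gap are minimizing orbits which are asymptotic to each other in the past and in the future. A nearby orbit can follow either of them at a very small cost. If the potential $W$ distinguishes the two sides, a very small multiple of $W$ makes one of these detours profitable.

\begin{demo}{proposition \ref{P4}}
Let $c$ be the class such that $\varrho(c)=\omega$. After a translation of $\theta$, the gaps which compose $G$ are the intervals $]x_j^-,x_j^+[$, taken modulo $1$, where
$$x_j^-=X(j\omega-0),\qquad x_j^+=X(j\omega).$$
They are pairwise disjoint, so
$$\phi:=\int_GW'=\sum_{j\in\Z}\bigl(W(x_j^+)-W(x_j^-)\bigr),$$
and the series converges absolutely. By assumption $\phi\ne0$.

\smallskip
\emph{Choice of the scale.} Let $q$ be a large denominator of a convergent of $\omega$, and let $\eta=1/(4q)$. For $0<|j|<q$, the distance from $j\omega$ to $\Z$ is greater than $1/(2q)$. The arcs $[j\omega,j\omega+\eta]$, for $|j|<q/2$, are thus pairwise disjoint in $\T$. So are the arcs $[x_j^-,X(j\omega+\eta)]$. If $d_j$ denotes the length of the latter arc, then $\sum_{|j|<q/2}d_j\le1$. We can therefore choose integers
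$$k\in\,]-q/2,-q/4[,\qquad l\in\,]q/4,q/2[,\qquad\text{with}\quad d_k\le 8/q,\quad d_l\le8/q .$$

\smallskip
\emph{One detour.} Let $\theta\in[0,\eta]$ and $\sigma\in\{+,-\}$. In the sequence $(X(\theta+j\omega))_j$, we replace the terms of index $k<j\le l$ by $x_j^\sigma$. All the steps of the new sequence are $c$-pairs, except perhaps
$$\bigl(X(\theta+k\omega),\,x_{k+1}^\sigma\bigr)\quad\text{and}\quad\bigl(x_l^\sigma,\,X(\theta+(l+1)\omega)\bigr).$$
Each of these two steps is obtained from a $c$-pair by moving its first term, by at most $d_k$ and $d_l$ respectively. By (\ref{jump}), the sum of $g_c$ along the new sequence is at most $C_1/q^2$, where $C_1>0$ does not depend on $q$. The sum of $W$ changes by
$$D^\sigma(\theta)=\sum_{k<j\le l}\bigl(W(x_j^\sigma)-W(X(\theta+j\omega))\bigr).$$
The difference $D^+(\theta)-D^-(\theta)$ does not depend on $\theta$, and it tends to $\phi$ when $q\to\infty$. For $q$ large and every $\theta$, one of the two numbers $|D^\pm(\theta)|$ is thus at least $|\phi|/4$. Hence there are a sign $\sigma$, a number $\epsilon\in\{-1,1\}$ and a Borel set $B\subset[0,\eta]$ such that
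\begin{equation}\label{B}
|B|\ge\frac\eta4=\frac1{16q}\qquad\text{and}\qquad\epsilon D^\sigma\le-\frac{|\phi|}4\ \text{ on }B .
\end{equation}

\smallskip
\emph{Detours with positive frequency.} We start from $z_i=X(\theta_0+i\omega)$. Each time that $\theta_0+i\omega\in B+n$ for some $n\in\Z$, we replace $z_{i+j}$ by $x_j^\sigma+n$ for $k<j\le l$. Two such times $i$ differ by at least $q$, and $l-k\le q-1$. So two modified blocks are always separated by an unmodified term, and the estimates for one detour apply to each block.

The resulting sequence $(y_i)$ stays at a bounded distance from $(z_i)$, so it has rotation number $\omega$. By the definition of $g_c$, the average of $h$ along it is the average of $g_c$ plus $c\omega-\alpha(c)=\beta(\omega)$. By Birkhoff's ergodic theorem, for almost every $\theta_0$:
\begin{enumerate}
\item[$\bullet$] the upper average of $h$ along $(y_i)$ is at most $\beta(\omega)+C_1|B|/q^2$;
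\item[$\bullet$] the average of $W$ along $(y_i)$ is $\int W\,d\mu_\omega+\int_BD^\sigma\,d\theta$.
\end{enumerate}
We use $(y_i)$ as a competitor in (\ref{beta}) for the potential $\epsilon sW$, where $s=8C_1/(|\phi|q^2)$. With (\ref{B}), we get
\begin{align*}
\beta_{\epsilon sW}(\omega)&\le\beta(\omega)+\epsilon s\int W\,d\mu_\omega+|B|\Bigl(\frac{C_1}{q^2}-\frac{s|\phi|}4\Bigr)\\
&\le\beta(\omega)+\epsilon s\int W\,d\mu_\omega-\frac{C_1}{16\,q^3}.
\end{align*}
The unmodified sequence $(z_i)$ gives
$$\beta_{-\epsilon sW}(\omega)\le\beta(\omega)-\epsilon s\int W\,d\mu_\omega .$$
We add these two inequalities. Since $q^{-3}$ is a fixed multiple of $s^{3/2}$ and $q$ is arbitrarily large, the proposition follows.
\end{demo}

We fix a sequence $(\varepsilon_n)$ as in the introduction. Let $Z_n$ be the set of the pairs $(\omega,t)\in\R\times[-1,1]^{\N^*}$ such that
$$\liminf_{s\to0}\ \frac{\beta_{V_t+se_n}(\omega)+\beta_{V_t-se_n}(\omega)-2\beta_{V_t}(\omega)}{s^2}=-\infty ,$$
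and let $Z=\bigcup_nZ_n$.

\begin{lemma}\label{L12}
The set $Z$ is Borel, and for every $\omega$ the set $\{t;\ (\omega,t)\in Z\}$ has measure zero. If $\omega$ is irrational and $(\omega,t)\notin Z$, then for $h_{V_t}$ either $K_\omega=\T$, or $K_\omega$ has zero length and exactly one orbit of gaps.
\end{lemma}

\begin{demo}{lemma \ref{L12} and corollary \ref{C5}}
By (\ref{beta}), $\beta_V(\omega)$ is concave in $V$ and $1$-Lipschitz in $V$ for the uniform norm. It is also continuous in $\omega$. So it is jointly continuous, and $Z$ is Borel. A concave function of one variable has a second order expansion at almost every point. We apply this to the variable $t_n$, the other variables being fixed. By Fubini's theorem, $\{t;\ (\omega,t)\in Z_n\}$ has measure zero.

Let $\omega$ be irrational, $(\omega,t)\notin Z$, and let $G$ be an orbit of gaps of $K_\omega$. Proposition \ref{P4}, applied to $h_{V_t}$, shows that $\int_Ge_n'=0$ for all $n$. All the Fourier coefficients of nonzero index of the indicator function of $G$ therefore vanish. As $G$ is open and nonempty, $|G|=1$. There is no room for a second orbit of gaps, and $|K_\omega|=0$. This proves the lemma, and corollary \ref{C5} follows.
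\end{demo}

\begin{demo}{theorem \ref{T3}}
\emph{Reduction.} For a given generating function, let $\Omega_0$ be the set of the real numbers which are not the rotation number of an invariant circle. It is open by item 3 of proposition \ref{P7} and Ascoli's theorem. If $\omega\notin\Omega_0$ is irrational, all the minimizing orbits of rotation number $\omega$ lie on one graph, which must be the invariant circle. So $\Nc^T\setminus\Ic$ and $\Nc_{\Omega_0}$ differ by a set of zero area, and theorem \ref{T1} gives
$$|\Nc^T\setminus\Ic|=|E_{\Omega_0}| .$$
Items 1 and 2 are thus both equivalent to $|E_{\Omega_0}|=0$, and they imply item 3.

\smallskip
\emph{Almost every potential.} By lemma \ref{L12} and Fubini's theorem, for almost every $t$ the set $\{\omega;\ (\omega,t)\in Z\}$ has measure zero. We fix such a $t$ and we consider $h_{V_t}$. By corollary \ref{C2}, we have $(\varrho(c),t)\notin Z$ for almost every $c\in E$, so that $K^c$ is either $\T$ or a set of zero length. By theorem \ref{T1}, for almost every $c\in E$ the measure $\mu^c$ has a density, which excludes the second case.

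Hence $K^c=\T$ for almost every $c\in E$, and the Mather set is an invariant circle. The function $X$ is then a homeomorphism. Its inverse conjugates the dynamics to the rotation, and it is a primitive of $m_c$. This proves item 1 and the last assertion.

\smallskip
\emph{Generic potentials.} Let $r\in\{2,\dots,\infty\}$. For $R\in\N$ and $V\in C^r(\T)$, let $a_R(V)$ and $i_R(V)$ be the areas of the parts of $\Nc^T$ and of $\Ic$, for $h_V$, which lie in $\T\times[-R,R]$.

Suppose that $V_n\to V$ and $z_n\to z$. If the orbit of $z_n$ is minimizing for $h_{V_n}$, then the orbit of $z$ is minimizing for $h_V$. If $z_n$ lies on an invariant circle for $h_{V_n}$, then the rotation numbers of these circles are bounded. By proposition \ref{P7} and Ascoli's theorem, $z$ lies on an invariant circle for $h_V$. The two families of compact sets are therefore upper semi-continuous in $V$, and so are the functions $a_R$ and $i_R$. Since $C^r(\T)$ is a Baire space, all these functions are continuous at each point of a residual set $\mathcal G$.

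Given $V\in C^r(\T)$, we apply the preceding part of the proof to $h_V$, with numbers $\varepsilon_n$ so small that all the $V_t$ lie in a prescribed neighborhood of $0$ in $C^r(\T)$. This shows that the equalities $a_R=i_R$, $R\in\N$, hold on a dense subset of $C^r(\T)$. By continuity they hold on $\mathcal G$. This is item 2.
\end{demo}

\section{Proof of proposition \ref{P6}}

We first claim that there is $\delta>0$ such that, for every $V$ small enough in $C^2(\T)$ and every irrational $\omega\in\Omega$, the set $K_\omega$ of $h_V$ misses an arc of length $\delta$. If not, there are $V_n\to0$ and $\omega_n\in\Omega$ such that the corresponding sets $K_{\omega_n}$ meet every arc of length $1/n$. The Mather sets are uniformly bounded and lie on uniformly Lipschitz graphs. A subsequence then converges to an invariant circle of $h$, whose rotation number is in $\Omega$. This contradicts the hypothesis.

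Choose a trigonometric polynomial $T$ of zero mean which is positive outside $]-\delta/2,\delta/2[$, and let $D$ be its degree. The constant term of a potential plays no role, so we consider the potentials $V=\sum_{n\le2D}t_ne_n$ with $t\in\R^{2D}$ small. As in the proof of lemma \ref{L12}, concavity, Fubini's theorem and proposition \ref{P4} show the following. For almost every $t$ and almost every $\omega\in\Omega$, each orbit of gaps $G$ of $K_\omega$ satisfies $\int_Ge_n'=0$ for all $n\le2D$.

We sum over the orbits of gaps and use $\int_\T e_n'=0$. This gives $\int_{K_\omega}e_n'=0$ for $n\le 2D$, and hence
$$\int_{K_\omega}T(x-a)\,dx=0\qquad\text{for every }a\in\T .$$
We take for $a$ the center of an arc of length $\delta$ which misses $K_\omega$. The integrand is then positive on $K_\omega$, so $|K_\omega|=0$. Thus $\mu_\omega$ is singular for almost every $\omega\in\Omega$, and the staircase of $h_V$ is complete above $\Omega$ by corollary \ref{C2}.\hfill$\square$

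\end{document}
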